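\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\fM}{\mathfrak M}

\title{Lacunary lengths, tube incidences and maximal operators along convex curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A directional maximal operator in the plane is bounded on $L^p$ either for all $p>1$ or for no finite $p$, according to the lacunarity of its directions. We allow arbitrary directions and impose lacunarity on the lengths instead. The dichotomy then fails, and the sharp critical exponent is $3/2$. As a consequence, the maximal operator along a convex plane curve obeying the doubling condition of Nagel, Vance, Wainger and Weinberg, known since 1985 to be bounded on $L^2$, is bounded on $L^p$ for every $p>3/2$. No smaller threshold is possible. The main tool is an incidence estimate of Szemer\'edi--Trotter type for tubes of arbitrary widths and spacings.
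\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

The directional maximal operator $D_\Omega$ takes the supremum of the averages of a function over centred segments with directions in $\Omega$. It is bounded on $L^p$ for all $p>1$ when $\Omega$ is lacunary of finite order \cite{NSW,SS,PR}. In the plane, the remaining direction sets admit Kakeya-type sets, and $D_\Omega$ is unbounded for every finite $p$. This theorem goes back to Bateman \cite{Bateman}. A gap in its proof was found in \cite{HRS}, and a corrected characterization is established in \cite{KLP}. Kroc and Pramanik \cite{KP} took up the problem in higher dimensions, and drew attention to the resulting dichotomy: boundedness for one finite exponent forces boundedness for all $p>1$.

In $D_\Omega$, every direction occurs with every length. The present article deals with operators in which the direction depends on the length. The classical example is the maximal operator along a plane curve $\Gamma(t)=(t,\gamma(t))$,
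\[
M_\gamma f(x):=\sup_{r>0}\frac1r\int_0^r|f(x-\Gamma(t))|\,dt.
\]
Under curvature hypotheses it is bounded for all $p>1$; see Stein and Wainger \cite{SW}. For a convex curve without such hypotheses, the tangent directions at different scales can form a sublacunary set. The standard substitute for curvature is the following.

\begin{definition}\label{def:doubling}
Let $\gamma:[0,\infty)\to\R$ be continuous and convex, with $\gamma(0)=0$ and right derivative $m$. Set $h(t):=tm(t)-\gamma(t)$. We call $\Gamma$ a \emph{doubling convex curve} if there is a constant $D\ge2$ such that
\[
0<2h(t)\le h(Dt)\qquad\text{for all }t>0.
\]
\end{definition}

Nagel, Vance, Wainger and Weinberg \cite{NVWW2} proved that doubling implies the $L^2$ boundedness of $M_\gamma$. They had earlier shown that it characterizes the $L^2$ boundedness of the Hilbert transform along an odd convex curve \cite{NVWW1}. The full range $p>1$ is known under stronger assumptions: doubling of $\gamma'$ \cite{Carlsson}, or the infinitesimal condition $th'(t)\ge\epsilon h(t)$ of Carbery, Christ, Vance, Wainger and Watson \cite{CCVWW}. To our knowledge, no exponent $p<2$ was known to be admissible under Definition \ref{def:doubling} alone.

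\subsection{Results}

Our first theorem determines the range of exponents for this class of curves, up to the endpoint.

\begin{theorem}\label{thm:curve}
For every doubling convex curve and every $p>3/2$,
\[
\|M_\gamma f\|_p\le C(p,D)\|f\|_p .
\]
There is a doubling convex curve for which $M_\gamma$ fails to be of restricted weak type $(p,p)$ for every $p<3/2$.
\end{theorem}

It is deduced from a result on segments. For $u,v\in\R^2$, write
\[
\cP(u,v):=\{au+bv:|a|+|b|\le1\}.
\]
We say that a sequence $u_1,u_2,\dots$ of pairwise non-parallel vectors is \emph{affinely lacunary} if
\begin{equation}\label{lac}
u_k\in\tfrac12\cP(u_i,u_j)\qquad\text{whenever }i<j<k.
\end{equation}
In that case we put $\cP_j:=\cP(u_j,u_{j+1})$. Given vectors $u_j$ and offsets $o_j$, define
\begin{equation}\label{defM}
\fM f(x):=\sup_{j\ge1}\int_0^1|f(x-o_j-tu_j)|\,dt.
\end{equation}

\begin{theorem}\label{thm:seg}
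Let $(u_j)$ be affinely lacunary, let $K\ge1$ be an integer, and suppose that $o_j\in\cP_{j-K}$ for all $j>K$. Then for every $p>3/2$,
\[
\|\fM f\|_p\le C_pK\|f\|_p,
\]
where $C_p$ depends only on $p$. For every $p<3/2$ this fails, already for $u_j=8^{-j}(j,1)$ and $o_j=0$.
\end{theorem}

Any sequence of distinct directions can be given lengths that obey \eqref{lac}. Theorem \ref{thm:seg} is thus a bound for arbitrary directions, with no loss in their number or separation. We record two consequences. The first shows that the dichotomy described above does not extend to convex bases that are invariant under translations only.

\begin{corollary}\label{cor:basis}
There are parallelograms $R_j$, centred at the origin and shrinking to it, such that the operator $\sup_j|R_j|^{-1}\int_{x+R_j}|f|$ is bounded on $L^p(\R^2)$ for all $p>3/2$ and unbounded for all $p<3/2$.
\end{corollary}

\begin{corollary}\label{cor:erg}
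Let $\R^2$ act measurably on a probability space, preserving the measure. For a line $v$ through the origin, let $\mathbf E_v$ be the conditional expectation onto the functions invariant under $v$. Then for every countable set $V$ of lines and every $p>3/2$,
\[
\Bigl\|\sup_{v\in V}|\mathbf E_vf|\Bigr\|_p\le C_p\|f\|_p .
\]
For $p<3/2$ this fails on the torus $\R^2/\Z^2$.
\end{corollary}

The new content of these statements is in the upper bounds. The lower bounds come from the lattice configuration that is extremal for the Szemer\'edi--Trotter theorem \cite{ST}, and we claim no novelty for that example. For earlier examples of singular maximal functions that are unbounded on $L^p$, see Christ \cite{Christ}. We do not settle the endpoint $p=3/2$, and our method is confined to the plane.

\subsection{Structure of the proofs and layout of the paper}

By duality, Theorem \ref{thm:seg} asks us to show that certain families of tubes overlap $\mu$ times only on a set of relative measure about $\mu^{-3}$. To see where this exponent comes from, think of unions of parallel infinite strips, one union for each direction, whose densities add up to $1$. Thicken every union by a factor slightly smaller than $\mu$. By orthogonality, the thickened strips overlap $\mu$ times only on a set of density about $\mu^{-1}$. Within that set, two of the original unions meet in a proportion about $\mu^{-2}$, provided that they are suitably transversal.

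We need to carry this out when the strips have unrelated widths, finite lengths and arbitrary angles. The thickening is done by a stopping time. The transversal pairs are found by Cramer's rule. Tubes that are too short to cross one another form nested chains, and these are counted separately.

The scheme is modelled on the cell decomposition proof of the Szemer\'edi--Trotter theorem \cite{CEGSW} and on the high--low method of Guth, Solomon and Wang \cite{GSW}. The dual formulation is that of C\'ordoba and Fefferman \cite{CF}, and the use of nested parallelograms adapted to a flat curve comes from \cite{CCVWW}. The exponent $3/2$ also appears in the two-ends inequality of Wang and Wu \cite{WW}, and in the work of Orponen and Roy \cite{OR} on Nikodym maximal functions with restricted directions. Those estimates lose a factor $\delta^{-\epsilon}$ for tubes of width $\delta$. Such a loss is not affordable here, and we do not use them.

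Section \ref{sec:lac} develops the consequences of \eqref{lac} and states the incidence estimate, Proposition \ref{prop:inc}. Sections \ref{sec:tubes} and \ref{sec:counts} prove it. The upper bounds for segments and for curves are obtained in Sections \ref{sec:seg} and \ref{sec:curve}. Section \ref{sec:lower} contains the lower bounds and the proofs of the corollaries.

\section{Affine lacunarity}\label{sec:lac}

\subsection{Examples}\label{sec:ex}

\begin{enumerate}
\item[(a)] Let a sequence of distinct directions be given. Once $u_1,\dots,u_{k-1}$ are chosen, condition \eqref{lac} only confines $u_k$ to a neighbourhood of the origin. So the lengths can be chosen inductively.
\item[(b)] The sequence $u_j=8^{-j}(j,1)$ is affinely lacunary. Indeed, for $i<j<k$ and $d=k-j$,
\[
(k,1)=-\frac d{j-i}(i,1)+\Bigl(1+\frac d{j-i}\Bigr)(j,1),
\]
and $8^{-d-1}d+8^{-d}(1+d)\le\frac12$.
\item[(c)] The vectors $t(1,m(t))$ tangent to a doubling convex curve are affinely lacunary when $t$ runs through a sufficiently sparse geometric sequence. This will follow from Lemma \ref{lem:curvegeom}.
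\end{enumerate}

\subsection{Cells and fibres}

Until the end of Section \ref{sec:seg}, we fix an affinely lacunary sequence. By \eqref{lac},
\begin{equation}\label{nested}
\cP_{j+1}\subseteq\cP_j .
\end{equation}
The \emph{$j$-coordinates} of the point $\alpha u_j+\beta u_{j+1}$ are $(\alpha,\beta)$. A \emph{cell of generation $j$} is a set that has the form $z+[0,1)^2$, $z\in\Z^2$, in these coordinates. The segments obtained by fixing $\beta$ in such a cell are the \emph{$j$-fibres}. For a parallelogram $R$, we write $cR$ for its closed concentric dilate by the factor $c$.

\begin{lemma}\label{lem:engulf}
Let $Q,Q'$ be cells of generations $j\le j'$. If $cQ$ meets $cQ'$, then $cQ'\subseteq5cQ$.
\end{lemma}

\begin{proof}
Two points of $cQ'$ differ by an element of $2c\cP_{j'}\subseteq2c\cP_j$. The $j$-coordinates of such an element are at most $2c$ in absolute value.
\end{proof}

\subsection{An orthogonality estimate}

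Set $A_jf(x):=\frac12\int_{-1}^1f(x-tu_j)\,dt$.

\begin{lemma}\label{lem:orth}
Let $f_1,\dots,f_n\in L^2$ be nonnegative, with $f_j\le2A_jf_j$ and $\sum_jA_{j+1}A_jf_j\le\Lambda'$. Then
\[
\int\Bigl(\sum_jf_j-2\Lambda'\Bigr)_+^2\le C\sum_j\|f_j\|_2^2 .
\]
\end{lemma}

\begin{proof}
The hypotheses give $\sum_jf_j-2\Lambda'\le2\sum_j(A_j-A_{j+1}A_j)f_j$. Fix a frequency $\xi$ and put $x_j=|\xi\cdot u_j|$. The multiplier of $A_j-A_{j+1}A_j$ is bounded by a constant times
\[
a_j:=\min(1,x_j^{-1})\min(1,x_{j+1}).
\]
By Plancherel's theorem and the Cauchy--Schwarz inequality, it is enough to prove that $\sum_ja_j\le C$.

Condition \eqref{lac} gives $x_k\le\frac12\max(x_i,x_j)$ for $i<j<k$. Hence each interval $(2^{r-1},2^r]$ contains $x_j$ for at most two indices $j$. The terms with $x_j>1$ are at most $x_j^{-1}$, and those with $x_{j+1}\le1$ are at most $x_{j+1}$, so both groups have bounded sum. A remaining index obeys $x_j\le1<x_{j+1}$. There is at most one such index, since $i<j$ and $x_i,x_j\le1$ imply $x_{j+1}\le\frac12$.
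\end{proof}

\subsection{The incidence estimate}

Let $g_1,\dots,g_n$ be compactly supported measurable functions, with $0\le g_j\le1$ and with $g_j$ constant on every $j$-fibre. For a cell $Q$ of generation $j\le n$, let $b_Q$ be the mean of $g_j$ over $Q$. Define
\begin{equation}\label{defB}
G:=\sum_jg_j,\qquad \Sigma:=\int G=\sum_Qb_Q|Q|,\qquad B_c:=\sum_Qb_Q1_{cQ},
\end{equation}
where $Q$ ranges over the cells of generations $1,\dots,n$.

\begin{proposition}\label{prop:inc}
Let $\ell\ge2$ be an integer, $\Lambda\ge1$ and $0<\eta<1$. Suppose that $B_{10}\le\Lambda$ everywhere. Then for all $\mu\ge2^{11}\ell^2\Lambda/\eta$,
\begin{equation}\label{inc}
|\{G>\mu\}|\le C_\ell\Bigl[\frac\eta{\mu^2}+\frac1\Lambda\Bigl(\frac\Lambda{\eta\mu}\Bigr)^\ell\Bigr]\Sigma .
\end{equation}
\end{proposition}

For $\Lambda=1$, $\eta=\mu^{\epsilon-1}$ and large $\ell$, the right hand side is $O(\mu^{\epsilon-3}\Sigma)$.

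\section{Families of intersecting tubes}\label{sec:tubes}

The hypotheses of Proposition \ref{prop:inc} are in force in this section and the next.

\subsection{Thickening}

Call a cell $Q$ \emph{dense} if $b_Q>\eta$. Let $Q$ be a cell of generation $j$ that is not dense. On $Q$, the function $g_j$ depends only on the coordinate $\beta$, which ranges over a unit interval. Select the maximal dyadic subintervals $J$ of this interval on which $g_j$ has mean greater than $\eta$. For each of them, the set of points of $Q$ with $\beta\in J$ is called a \emph{tube} $T$. We write
\[
j(T):=j,\quad Q(T):=Q,\quad w(T):=|J|\le\tfrac12,\quad g_T:=g_j1_T,\quad T^*:=8T.
\]
Tubes of the same generation are disjoint. The selection gives
\begin{equation}\label{CZ}
\int g_T\le2\eta|T|,\qquad\sum_{T:\,Q(T)=Q}|T|\le\frac{b_Q|Q|}\eta,\qquad\sum_T|T|\le\frac\Sigma\eta .
\end{equation}
Moreover, $g_j\le\eta$ almost everywhere on the part of $Q$ not covered by its tubes. Set
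\[
G':=\sum_Tg_T,\qquad\Psi:=\sum_T1_{T^*}.
\]

\begin{lemma}\label{lem:thick}
The following estimates hold:
\begin{align}
|\{G>\mu,\ G'\le\mu/2\}|&\le C\eta\mu^{-2}\Sigma,\label{outside}\\
\int_{\{\Psi\ge64\Lambda/\eta\}}\Psi^2&\le C\eta^{-1}\Sigma.\label{coarse}
\end{align}
\end{lemma}

\begin{proof}
A point lies in at most $\Lambda/\eta$ dense cells, so these contribute at most $\mu/4$ to $G$. Let $g_j^0$ be the restriction of $g_j$ to the complement of the dense cells and the tubes of generation $j$. On the set in \eqref{outside} we have $\sum_jg_j^0>\mu/4$. As $g_j^0$ is constant on $j$-fibres, $g_j^0\le2A_jg_j^0$. Also
\[
\sum_jA_{j+1}A_jg_j^0\le B_3\le\Lambda,\qquad\sum_j\|g_j^0\|_2^2\le\eta\Sigma .
\]
Lemma \ref{lem:orth} and Chebyshev's inequality give \eqref{outside}.

Next let $f_j:=\sum_{j(T)=j}1_{T^*}$, so that again $f_j\le2A_jf_j$. For a tube of generation $j$ with $Q(T)=Q$,
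\[
A_{j+1}A_j1_{T^*}\le\frac{16|T|}{|Q|}1_{10Q}.
\]
By \eqref{CZ}, it follows that $\sum_jA_{j+1}A_jf_j\le16\Lambda/\eta$. Let $M_{\rm str}$ be the strong maximal operator in the $j$-coordinates. For $\psi\ge0$,
\[
\int f_j\psi\le64\sum_{j(T)=j}\int_TM_{\rm str}\psi\le C\Bigl(\sum_{j(T)=j}|T|\Bigr)^{1/2}\|\psi\|_2 .
\]
Hence $\sum_j\|f_j\|_2^2\le C\Sigma/\eta$. Lemma \ref{lem:orth} now gives $\int(\Psi-32\Lambda/\eta)_+^2\le C\Sigma/\eta$, which implies \eqref{coarse}.
\end{proof}

\subsection{Intersection of two tubes}

Let $T$ be a tube of generation $j$. Define a linear functional $n_T$ by
\[
n_T(u_j)=0,\qquad n_T(u_{j+1})=1/w(T).
\]
Let $S_T:=T+\R u_j$ be the infinite strip through $T$. On it, $n_T$ ranges over an interval of length $1$. By \eqref{lac},
\begin{equation}\label{decay}
|n_T(u_{k+1})|\le\tfrac12|n_T(u_k)|\qquad\text{for }k>j.
\end{equation}
Let $e(T)$ be the largest $k$ for which $|n_T(u_k)|\ge1$, and define the integer interval
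\[
I(T):=\{j,j+1,\dots,e(T)\}.
\]
Thus a later generation $k$ belongs to $I(T)$ when $u_k$ is long enough to cross $T$. Two distinct tubes are \emph{linked} if they have a common point and $I(T)\cap I(T')\ne\emptyset$.

\begin{lemma}\label{lem:two}
Let $T,T'$ be tubes of generations $j<j'$ with a common point $x$.
\begin{enumerate}
\item[(i)] If they are linked, then every $y$ with $|n_T(y-x)|\le2$ and $|n_{T'}(y-x)|\le2$ lies in $T^*\cap(T')^*$. In particular, $S_T\cap S_{T'}\subseteq T^*\cap(T')^*$.
\item[(ii)] If they are not linked, then $Q(T')\subseteq T^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $y-x=\alpha u_{j'}+\beta u_{j'+1}$. In case (i), $|\beta|\le2w(T')\le1$ and $|n_T(u_{j'})|\ge1$. By \eqref{decay},
\[
|\alpha|\,|n_T(u_{j'})|\le2+\tfrac12|n_T(u_{j'})|,
\]
so $|\alpha|\le\frac52$. Therefore $y-x\in\frac72\cP_{j'}\subseteq\frac72\cP_j$. For each of the two tubes, the first coordinate of $y-x$ is thus at most $\frac72$, and the second is at most twice the width. This places $y$ in both dilates.

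In case (ii), $|n_T(u_{j'})|<1$. If $y\in Q(T')$, then $|\alpha|,|\beta|\le1$. So $|n_T(y-x)|\le\frac32$ and $y-x\in2\cP_j$, whence $y\in T^*$.
\end{proof}

\section{Tube counts}\label{sec:counts}

\subsection{Chains of tubes}

A \emph{chain} is a sequence of tubes $(T_1,\dots,T_\ell)$ such that $Q(T_{a+1})\subseteq T_a^*$ for $1\le a<\ell$.

\begin{lemma}\label{lem:chain}
$\displaystyle\sum_{\rm chains}|T_\ell|\le\Bigl(\frac{64\Lambda}\eta\Bigr)^{\ell-1}\frac\Sigma\eta$.
\end{lemma}

\begin{proof}
For every tube $T$, \eqref{CZ} gives
\[
\sum_{T':\,Q(T')\subseteq T^*}|T'|\le\frac1\eta\sum_{Q\subseteq T^*}b_Q|Q|\le\frac1\eta\int_{T^*}B_1\le\frac{64\Lambda}\eta|T|.
\]
Sum over $T_\ell,T_{\ell-1},\dots,T_2$ in turn, and use \eqref{CZ} once more for $T_1$.
\end{proof}

\subsection{Rich pairs of tubes}

An ordered pair $(T,T')$ of linked tubes is \emph{rich} if $\Psi\ge64\Lambda/\eta$ throughout $S_T\cap S_{T'}$.

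\begin{lemma}\label{lem:rich}
$\displaystyle\sum_{(T,T')\text{ rich}}\int g_Tg_{T'}\le C\eta\Sigma$.
\end{lemma}

\begin{proof}
Extend $g_T$ to $S_T$ as a function of $n_T$ alone, and extend $g_{T'}$ likewise. Both extensions have mean at most $2\eta$ across their strips. The functionals $n_T,n_{T'}$ are linearly independent, so Fubini's theorem in these coordinates yields
\[
\int g_Tg_{T'}\le4\eta^2|S_T\cap S_{T'}|.
\]
By Lemma \ref{lem:two}(i), a point $y$ lies in $S_T\cap S_{T'}$ for at most $\Psi(y)^2$ rich pairs. It lies in none unless $\Psi(y)\ge64\Lambda/\eta$. The claim follows from \eqref{coarse}.
\end{proof}

\subsection{Tubes and a point}

The next lemma shows that one of these two configurations is abundant at every point of high multiplicity.

\begin{lemma}\label{lem:point}
If $G'(x)>\mu/2$, then at least one of the following holds.
\begin{enumerate}
\item[(i)] There are at least $(\mu/2)^\ell/(2\,\ell!)$ chains with $x\in T_\ell$.
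\item[(ii)] $\displaystyle\sum_{(T,T')\text{ rich}}g_T(x)g_{T'}(x)\ge\frac18\Bigl(\frac\mu{4\ell^2}\Bigr)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give each tube $T\ni x$ the weight $g_T(x)\le1$. These tubes have distinct generations, and their total weight exceeds $\mu/2$. Draw tubes independently, with probabilities proportional to the weights. Let $\varrho$ be the probability that $I(T)$ meets $I(T')$ for two such tubes.

Suppose that $\varrho\le\ell^{-2}$. With probability at least $\frac12$, the intervals of $\ell$ drawn tubes are pairwise disjoint. Arranged by increasing generation, the tubes then form a chain, by Lemma \ref{lem:two}(ii). A given chain arises with probability at most $\ell!\,(\mu/2)^{-\ell}$. This proves (i).

Suppose now that $\varrho>\ell^{-2}$. When two intervals meet, the left endpoint of one lies in the other. So $j(T')\in I(T)$ with probability at least $\varrho/2$. Consequently there is an integer $k$ for which the family
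\[
\mathcal C:=\{T\ni x:k\in I(T)\}
\]
has total weight $W\ge\mu/(4\ell^2)\ge12$. Any two distinct tubes of $\mathcal C$ are linked.

Draw $T_1,T_2,T_3$ independently from $\mathcal C$, according to the weights, and write $n_a=n_{T_a}$. By symmetry, $|\det(n_1,n_2)|$ is a largest one of the three numbers $|\det(n_a,n_b)|$, $a<b$, with probability at least $\frac13$. The event $T_1=T_2$ has probability at most $1/W\le\frac1{12}$. By Cramer's rule, the event
\begin{equation}\label{cramer}
T_1\ne T_2\quad\text{and}\quad n_3=c_1n_1+c_2n_2\ \text{ with }|c_1|,|c_2|\le1
\end{equation}
therefore has probability at least $\frac14$. Call $(T_1,T_2)$ \emph{good} if, given this pair, \eqref{cramer} has conditional probability at least $\frac18$. The good pairs have probability at least $\frac18$, which means that
\[
\sum_{(T_1,T_2)\text{ good}}g_{T_1}(x)g_{T_2}(x)\ge W^2/8.
\]

It remains to check that a good pair is rich. Let $y\in S_{T_1}\cap S_{T_2}$, so that $|n_1(y-x)|,|n_2(y-x)|\le1$. If $T_3$ obeys \eqref{cramer}, then $|n_3(y-x)|\le2$. Since $T_3$ is linked to at least one of $T_1,T_2$, Lemma \ref{lem:two}(i) gives $y\in T_3^*$. The tubes $T_3$ in question have total weight at least $W/8$, and each has weight at most $1$. Hence
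\[
\Psi(y)\ge\frac W8\ge\frac\mu{32\ell^2}\ge\frac{64\Lambda}\eta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:inc}]
By \eqref{outside}, we need only consider the points where $G'>\mu/2$. By Lemma \ref{lem:chain}, those that obey alternative (i) of Lemma \ref{lem:point} form a set of measure at most
\[
C_\ell\,\mu^{-\ell}\Bigl(\frac\Lambda\eta\Bigr)^{\ell-1}\frac\Sigma\eta=\frac{C_\ell}\Lambda\Bigl(\frac\Lambda{\eta\mu}\Bigr)^\ell\Sigma .
\]
By Lemma \ref{lem:rich}, those that obey (ii) form a set of measure at most $C_\ell\,\eta\mu^{-2}\Sigma$.
\end{proof}

\section{Proof of the upper bound for segments}\label{sec:seg}

\subsection{A reformulation of Theorem \ref{thm:seg}}

Let $\mathbb E_j$ denote averaging over $j$-fibres. A segment with side vector $u_j$ is covered by the two $j$-fibres that contain its endpoints. So for $f\ge0$,
\[
\int_0^1f(x-o_j-tu_j)\,dt\le\mathbb E_jf(x-o_j)+\mathbb E_jf(x-o_j-u_j).
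\]
It therefore suffices to bound $\sup_{j\le n}\mathbb E_jf(x-o_j)$, uniformly in $n$, under the assumption
\begin{equation}\label{offset}
o_j\in2\cP_{j-K}\qquad\text{for }j>K.
\end{equation}

\begin{proposition}\label{prop:dual}
Assume \eqref{offset}. Let $F_1,\dots,F_n$ be disjoint bounded measurable sets with union $F$, and put $g_j:=\mathbb E_j1_{F_j-o_j}$. Then $G=\sum_jg_j$ obeys
\[
\int G^q\le C_qK^{q-1}|F|\qquad\text{for }1<q<3.
\]
\end{proposition}

Assuming this, let $E$ be a bounded set and $\lambda>0$. Let $F$ be the set where $\sup_{j\le n}\mathbb E_j1_E(x-o_j)>\lambda$. Partition it into sets $F_j$ on which the $j$th average exceeds $\lambda$. For $3/2<p<\infty$ and $q=p'$,
\[
\lambda|F|\le\sum_j\int_{F_j}\mathbb E_j1_E(x-o_j)\,dx=\int_EG\le C_pK^{1/p}|E|^{1/p}|F|^{1/q}.
\]
This is a restricted weak type $(p,p)$ estimate. Marcinkiewicz interpolation with the trivial $L^\infty$ bound gives the upper bound in Theorem \ref{thm:seg}.

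\subsection{Proof of Proposition \ref{prop:dual}}

We use the notation \eqref{defB}. Here $\Sigma=|F|$, and $b_Q|Q|=|F_j\cap(Q+o_j)|$ for a cell $Q$ of generation $j$.

\begin{lemma}\label{lem:JN}
For every integer $\ell\ge1$, we have $\int B_{50}^\ell\le C_\ell K^{\ell-1}|F|$.
\end{lemma}

\begin{proof}
Let $Q$ be a cell of generation $i$. We claim that
\begin{equation}\label{carleson}
\sum_{Q'}b_{Q'}|Q'|\le CK|Q|,
\end{equation}
where the sum is over the cells $Q'\subseteq250Q$ of generations $j\ge i$. Each of the generations $i\le j<i+K$ contributes at most $|250Q|$. If $j\ge i+K$, then $o_j\in2\cP_i$ by \eqref{offset} and \eqref{nested}, so generation $j$ contributes at most $|F_j\cap254Q|$. Since the $F_j$ are disjoint, \eqref{carleson} follows.

Expand $B_{50}^\ell$ and order the cells by generation. By Lemma \ref{lem:engulf},
\[
\int B_{50}^\ell\le\ell!\sum b_{Q_1}\cdots b_{Q_\ell}|50Q_\ell|,
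\]
the sum being over sequences of nondecreasing generations with $Q_{a+1}\subseteq250Q_a$. Apply \eqref{carleson} $\ell-1$ times.
\end{proof}

Fix $0<\epsilon<\frac12$ with $q<3-2\epsilon$, and an integer $\ell\ge3/\epsilon$. For $\nu>1$, set
\[
\mu:=K\nu,\qquad\Lambda:=K\nu^\epsilon,\qquad\eta:=\nu^{2\epsilon-1}.
\]
By Lemma \ref{lem:JN}, the set $X:=\{B_{50}>\Lambda\}$ has measure at most $C_\ell K^{-1}\nu^{-3}|F|$.

Call a cell \emph{regular} if it is not contained in $X$. For each $j$, replace $g_j$ by zero on the cells of generation $j$ that are not regular. This does not change $G$ outside $X$, and it does not increase $\Sigma$.

We claim that the modified functions obey $B_{10}\le\Lambda$ everywhere. Given $y$, choose a regular cell $Q'$ of largest generation with $y\in10Q'$; if there is none, there is nothing to prove. Pick $x\in Q'\setminus X$. By Lemma \ref{lem:engulf}, every regular cell $Q$ with $y\in10Q$ satisfies $x\in50Q$. So the modified $B_{10}(y)$ is at most the original $B_{50}(x)$, and this is at most $\Lambda$.

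Since $\eta\mu/\Lambda=\nu^\epsilon$, Proposition \ref{prop:inc} applies as soon as $\nu^\epsilon\ge2^{11}\ell^2$. For the original function $G$, we conclude that
\[
|\{G>K\nu\}|\le|X|+C_\ell\bigl[K^{-2}\nu^{2\epsilon-3}+K^{-1}\nu^{-3}\bigr]|F|\le C_\ell K^{-1}\nu^{2\epsilon-3}|F|.
\]
For smaller $\nu>0$, we use $|\{G>K\nu\}|\le|F|/(K\nu)$. Integrating these bounds against $qK^q\nu^{q-1}\,d\nu$ completes the proof. \qed

\section{Proof of the upper bound for curves}\label{sec:curve}

Let $\Gamma$ be a doubling convex curve. Constants in this section may depend on $D$. We approximate each dyadic arc of $\Gamma$ by $2^s$ thin parallelograms. Theorem \ref{thm:seg} will control the approximations, and Plancherel's theorem will control their differences.

\subsection{Tangent vectors}

For $0<a<b$ we have $h(b)-h(a)=\int_{(a,b]}t\,dm(t)$. Hence
\begin{equation}\label{hm}
\frac{h(b)-h(a)}b\le m(b)-m(a)\le\frac{h(b)-h(a)}a .
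\end{equation}
With $\kappa:=\log2/\log D\le1$, doubling gives
\begin{equation}\label{doub}
m(Da)-m(a)\ge\frac{h(Da)}{2Da}\ge\frac{h(a)}{Da}>0,\qquad h(t)\le2\Bigl(\frac ta\Bigr)^\kappa h(a)\quad(t\le a).
\end{equation}
Write $\tau(t):=t(1,m(t))$.

\begin{lemma}\label{lem:curvegeom}
If $0<c\le a\le b/D$, then both $\tau(c)$ and $\Gamma(c)$ lie in $5D(c/a)^{\kappa/2}\cP(\tau(a),\tau(b))$.
\end{lemma}

\begin{proof}
Let $\theta=(c/a)^{\kappa/2}$ and $c'=\sqrt{ac}$, and let $y=(c,y_2)$ be either of the two points. Split $m(a)-m(c)$ at $c'$ and use \eqref{hm} and \eqref{doub}. This gives
\[
|y_2-cm(a)|\le h(c)+c\bigl(m(a)-m(c)\bigr)\le h(c')+\frac c{c'}h(a)\le3\theta h(a).
\]
If $y=\alpha\tau(b)+\beta\tau(a)$, then
\[
\alpha b\bigl(m(b)-m(a)\bigr)=y_2-cm(a),\qquad\alpha b+\beta a=c.
\]
By \eqref{doub}, $|\alpha|b\le3D\theta a$. So $|\alpha|\le3\theta$ and $|\beta|\le(1+3D)\theta$.
\end{proof}

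\subsection{Approximation by parallelograms}

For $j\in\Z$ and $s\ge0$, let $\mathcal D_j^s$ be the partition of $[2^{-j},2^{-j+1}]$ into $2^s$ equal intervals. For $I=[a,b]\in\mathcal D_j^s$, let $\sigma_I$ be the image under $\Gamma$ of the measure $2^j\,dt$ on $I$. Set
\[
\Delta_I:=m(b)-m(a),\qquad w_I:=|I|\Delta_I .
\]
Let $\phi_w$ be the uniform probability measure on $\{0\}\times[-w,w]$, with $\phi_0$ the point mass at the origin. Define
\[
\sigma_j:=\sum_{I\in\mathcal D_j^s}\sigma_I,\qquad\sigma_j^s:=\sum_{I\in\mathcal D_j^s}\sigma_I*\phi_{w_I}.
\]
The measure $\sigma_j$ does not depend on $s$, and $M_\gamma f\le2\sup_j\sigma_j*|f|$. For continuous $f$, we have $\sigma_j^s*f\to\sigma_j*f$ pointwise as $s\to\infty$.

\begin{lemma}\label{lem:Lp}
For $p>3/2$, we have $\|\sup_j\sigma_j^s*|f|\,\|_p\le C_p(1+s)\|f\|_p$.
\end{lemma}

\begin{proof}
Fix $1\le r\le2^s$. Let $I_j$ be the $r$th interval of $\mathcal D_j^s$, with left endpoint $a_j$, and put
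\[
u_j:=|I_j|(1,m(a_j)),\qquad o_j:=\Gamma(a_j).
\]
The arc over $I_j$ lies within vertical distance $w_{I_j}$ of the segment $o_j+[0,1]u_j$. Denoting by $M_2$ the Hardy--Littlewood maximal operator in the second variable, we get
\[
\sigma_{I_j}*\phi_{w_{I_j}}*|f|(x)\le2^{1-s}\int_0^1M_2f(x-o_j-tu_j)\,dt.
\]

Now $u_j=\lambda_j\tau(a_j)$ with $2^{-s-1}\le\lambda_j\le2^{-s}$. By Lemma \ref{lem:curvegeom}, there is an integer $R=R(D)$ such that the $u_j$ are affinely lacunary along each residue class modulo $R$. They are pairwise non-parallel along such a class by \eqref{doub}. The same lemma shows that, for $i<j<k$ in one class,
\[
o_k\in C2^{s-\kappa(k-j)/2}\,\cP(u_i,u_j).
\]
So the hypothesis of Theorem \ref{thm:seg} holds along each class with some $K\le C(1+s)$. Apply that theorem to the indices $j\ge-j_0$ in each class, and let $j_0\to\infty$. Summing over the $R$ classes and the $2^s$ values of $r$ proves the lemma.
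\end{proof}

\begin{lemma}\label{lem:L2}
The Fourier transforms $d_j$ of the measures $\sigma_j^{s+1}-\sigma_j^s$ obey
\[
\sum_j|d_j(\xi)|\le C(1+s)^22^{-s}\qquad\text{for all }\xi.
\]
\end{lemma}

\begin{proof}
If $\xi_2=0$, then every $d_j(\xi)$ vanishes. Otherwise, set
\[
m_*:=-\xi_1/\xi_2,\qquad y_j:=2^{-j-s}|\xi_2|,\qquad H_j:=|\xi_2|\,h(2^{-j}).
\]
For $I=[a,b]\in\mathcal D_j^s$, let $\rho_I$ be the distance from $m_*$ to $[m(a),m(b)]$. Let $I'$ be one of the halves of $I$. The phase $\xi\cdot\Gamma(t)$ has a monotone derivative, so van der Corput's lemma gives
\[
|\widehat{\sigma_{I'}}(\xi)|\le\frac{C2^{-s}}{1+y_j\rho_I}.
\]
Since $w_{I'}\le w_I$, we also have $|\widehat{\phi_{w_{I'}}}(\xi)-\widehat{\phi_{w_I}}(\xi)|\le C\min(1,y_j\Delta_I)$. Therefore
\begin{equation}\label{dj}
|d_j(\xi)|\le C2^{-s}\sum_{I\in\mathcal D_j^s}\frac{\min(1,y_j\Delta_I)}{1+y_j\rho_I}.
\end{equation}
We estimate this sum in three ways.

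First, the intervals $[m(a),m(b)]$ have disjoint interiors. On either side of $m_*$, the number $y_j\rho_I$ is at least the sum of the numerators of the intervals lying closer to $m_*$. The numerators add up to at most $2^s$, so comparison with $\int_0^{2^s}dt/(1+t)$ gives
\begin{equation}\label{d1}
|d_j(\xi)|\le C(1+s)2^{-s}.
\end{equation}

Second, $\sum_I\Delta_I\le2^jh(2^{-j+1})$ by \eqref{hm}. Hence
\begin{equation}\label{d2}
|d_j(\xi)|\le CH_{j-1}.
\end{equation}

Third, call $j$ \emph{exceptional} if $m(2^{-j}/D)\le m_*\le m(2^{-j+1}D)$. Since $m(Dt)>m(t)$ for all $t$, there are only $O(1)$ exceptional indices. For every other $j$, \eqref{doub} gives $\rho_I\ge C^{-1}2^jh(2^{-j})$ for all $I\in\mathcal D_j^s$. So
\begin{equation}\label{d3}
|d_j(\xi)|\le C2^s/H_j .
\end{equation}

The sequence $H_j$ is nonincreasing, and it drops by a factor of at least $2$ over every $\lceil\log_2D\rceil$ steps. By \eqref{d2}, the indices with $H_{j-1}<2^{-s}$ contribute $O(2^{-s})$. By \eqref{d3}, so do the non-exceptional indices with $H_j>4^s$. There remain $O(1+s)$ indices, and for these we use \eqref{d1}.
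\end{proof}

\subsection{Conclusion of the proof}

Consider the linear operator
\[
U_sf:=\bigl((\sigma_j^{s+1}-\sigma_j^s)*f\bigr)_{j\in\Z}.
\]
By Lemma \ref{lem:L2} and Plancherel's theorem, its norm from $L^2$ to $L^2(\ell^\infty)$ is at most $C(1+s)^22^{-s}$. By Lemma \ref{lem:Lp}, its norm from $L^{p_0}$ to $L^{p_0}(\ell^\infty)$ is at most $C_{p_0}(1+s)$ for every $p_0>3/2$. By interpolation, its norm on $L^p$ decays exponentially in $s$ for each $3/2<p\le2$.

For continuous $f\ge0$ of compact support,
\[
\sup_j\sigma_j*f\le\sup_j\sigma_j^0*f+\sum_{s\ge0}\|U_sf\|_{\ell^\infty}.
\]
Lemma \ref{lem:Lp} bounds the first term. This proves the upper bound in Theorem \ref{thm:curve} for $3/2<p\le2$ and such $f$, and it extends to $L^p$ by density. Larger $p$ follow by interpolation with $L^\infty$. \qed

\section{Proof of the lower bounds}\label{sec:lower}

\subsection{A lattice configuration}

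\begin{proposition}\label{prop:lower}
Let $u_j$ be any nonzero vectors parallel to $(j,1)$, and let the offsets $o_j$ be arbitrary. Then the operator \eqref{defM} is not of restricted weak type $(p,p)$ for any $p<3/2$.
\end{proposition}

\begin{proof}
Let $q$ be a large integer and $\delta:=q^{-3}$. Consider the coprime pairs $(a,b)$ with $1\le a\le b$ and $q/2<b\le q$. Their number is comparable to $q^2$. To each pair we attach the index $j=q!\,a/b$. In the coordinates
\[
y=\rho\,(x_2,\ x_1/q!),
\]
the vector $u_j$ has slope $a/b$. Choose $\rho$ so large that each of these finitely many vectors has horizontal extent at least $2q$. A linear change of variables does not affect the operator norms, so we work in the coordinates $y$. Let
\[
E:=\Z^2+[-\delta,\delta]^2,\qquad W_{a,b}:=\{y:\operatorname{dist}(ay_1-by_2,\Z)\le b\delta/2\}.
\]

If $y\in W_{a,b}$, the line through $y$ with slope $a/b$ passes within vertical distance $\delta/2$ of a lattice point. It does so once in every horizontal period of length $b$, and each time it stays in $E$ for a horizontal length of at least $\delta$. The average of $1_E$ over the $j$th segment is therefore at least $\delta/(2q)$ on a translate of $W_{a,b}$.

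Viewed in the torus $\R^2/\Z^2$, each of these translates has measure $b\delta$, which is comparable to $q^{-2}$. They are pairwise independent, because
\[
y\mapsto(ay_1-by_2,\ a'y_1-b'y_2)
\]
is a surjective endomorphism of the torus when $a/b\ne a'/b'$. If $S$ is the sum of their measures, then $S$ is comparable to $1$, and by the Cauchy--Schwarz inequality their union has measure at least $S^2/(S+S^2)$.

Thus $\fM1_E\ge q^{-4}/2$ on a periodic set whose density is bounded below, whereas $E$ has density $4q^{-6}$. Intersecting $E$ with a large square, we see that restricted weak type $(p,p)$ would imply $q^{-4p}\le Cq^{-6}$ for all large $q$. This forces $p\ge3/2$.
\end{proof}

Together with example (b) of Section \ref{sec:ex}, this completes the proof of Theorem \ref{thm:seg}.

\subsection{An extremal curve}

Define $\gamma$ by $\gamma(0)=0$ and
\[
m(t)=\frac1j\quad\text{for }2^{-j}\le t<2^{-j+1},\ j\ge1,\qquad m(t)=2t\quad\text{for }t\ge1.
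\]
On $(0,1]$, the function $h$ increases only by jumps. The jump at $2^{-j}$ is $2^{-j}/(j(j+1))$, and the jump at $1$ is $1$. Each jump is at least twice the one to its left, so $h(2t)\ge2h(t)>0$ for $t<1$. For $t\ge1$ we have $h(t)=t^2+c$ with $0<c<1$, and the same inequality holds. Hence $\Gamma$ is a doubling convex curve with $D=2$.

Over $[2^{-j},2^{-j+1}]$ the curve is a segment parallel to $(j,1)$. So $M_\gamma\ge\frac12\fM$ for an operator $\fM$ of the kind treated in Proposition \ref{prop:lower}. This completes the proof of Theorem \ref{thm:curve}. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:basis}]
Let $u_j=8^{-j}(j,1)$ and
\[
R_j:=\{tu_j+(0,z):|t|\le1,\ |z|\le w_j\}.
\]
The average of $|f|$ over $x+R_j$ is at most the average of $M_2f$ over $x+[-1,1]u_j$. So Theorem \ref{thm:seg}, applied to $(u_j)$ and $(-u_j)$, gives the upper bound for any widths $w_j$.

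Now apply the proof of Proposition \ref{prop:lower} to the segments $[-1,1]u_j$. A given index $j$ is used for only finitely many $q$, since $j\ge(q-1)!$. Choose $w_j\to0$ so that, for each of these $q$, the vector $(0,w_j)$ has length at most $\delta$ in the coordinates $y$. The same lower bounds then hold for the averages over $R_j$, once $E$ is replaced by $\Z^2+[-2\delta,2\delta]^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:erg}]
We may assume that $V$ is finite and $p<\infty$. By example (a) of Section \ref{sec:ex}, there is an affinely lacunary sequence whose first terms span the lines of $V$. For every $\rho>0$, the sequence $(\rho u_j)$ is also affinely lacunary. By Theorem \ref{thm:seg} and Calder\'on's transference principle \cite{Calderon}, the maximum of the ergodic averages along the corresponding segments $[0,\rho]u_j$ is bounded on $L^p$, uniformly in $\rho$ and $V$. As $\rho\to\infty$, these averages converge in $L^p$ to the functions $\mathbf E_vf$, by the mean ergodic theorem. This proves the upper bound.

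On the torus, take $V$ to be the lines of rational slope. The proof of Proposition \ref{prop:lower} shows that $\sup_v\mathbf E_v1_E\ge q^{-4}/2$ on a set of measure bounded below, while $|E|=4q^{-6}$.
\end{proof}

\end{document}
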